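\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\hhat}{\widehat h}
\newcommand{\FS}{\mathrm{FS}}
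\newcommand{\Ram}{\mathrm{Ram}}
\newcommand{\Sk}{\mathrm{Sk}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title[Dynamical Manin-Mumford for monic endomorphisms]{The Dynamical Manin-Mumford and Bogomolov Conjectures for monic endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an endomorphism of $\bP^r$ over $\Qbar$, of degree $d\ge2$, with a totally invariant complete flag of linear subspaces. An example is any polynomial map of $\bA^r$ whose $i$-th coordinate is $z_i^d$ plus terms of lower degree in all the variables. We show that a subvariety of any dimension with a Zariski dense set of preperiodic points, or of points of small canonical height, is preperiodic. The proof studies the valuations at infinity defined by the iterates of the subvariety. An entropy estimate derived from the product formula shows that their limits are totally invariant, and a log canonical Calabi-Yau structure allows us to remove such valuations by equivariant blow-ups.
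\end{abstract}

\maketitle

\section{Introduction}

In this paper Zhang's Dynamical Manin-Mumford and Dynamical Bogomolov Conjectures \cite[Conjectures~1.2.1 and~4.1.7]{Zh06} are established over $\Qbar$ for monic endomorphisms of projective space. The conjectures hold in their original form, in every dimension and codimension, with no genericity assumption on the map or on the subvariety.

We call an endomorphism $f=[F_0:\dots:F_r]$ of $\bP^r$ of degree $d\ge2$ \emph{monic} if
\begin{equation}\label{monic}
F_i\equiv x_i^d \pmod{x_0,\dots,x_{i-1}}\qquad(0\le i\le r).
\end{equation}
Up to a linear change of coordinates, this says that $f$ has a totally invariant complete flag of linear subspaces. The basic examples are the polynomial maps
\begin{equation}\label{affine}
(z_1,\dots,z_r)\mapsto\bigl(z_1^d+P_1(z_1,\dots,z_r),\ \dots,\ z_r^d+P_r(z_1,\dots,z_r)\bigr),\qquad \deg P_i<d,
\end{equation}
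with arbitrary $P_i$. The class also contains all regular polynomial skew products and all symmetric powers of polynomials in one variable. Subvarieties are irreducible, and a subvariety $Y$ is \emph{preperiodic} if $f^m(Y)=f^n(Y)$ for some $m\ne n$. We write $\hhat_f$ for the canonical height.

\begin{theorem}\label{main}
Let $f$ be a monic endomorphism of $\bP^r$ and let $Y\subset\bP^r$ be a subvariety, both defined over $\Qbar$. The following are equivalent:
\begin{enumerate}
\item[(i)] $Y$ is preperiodic;
\item[(ii)] $Y$ contains a Zariski dense set of preperiodic points;
\item[(iii)] for every $\epsilon>0$, the set $\{x\in Y(\Qbar):\hhat_f(x)<\epsilon\}$ is Zariski dense in $Y$.
\end{enumerate}
\end{theorem}

Zhang conjectured these equivalences for all polarized endomorphisms. For the power map they amount to the Manin-Mumford and Bogomolov theorems for tori \cite{Zh95a}. In general (ii) does not imply (i), because of examples built from complex multiplication \cite{GTZ}. Ghioca, Nguyen and Ye \cite{GNY1,GNY2} solved the problem for split endomorphisms of $(\bP^1)^r$, by comparing the measures which come from the different factors; uniform versions appear in \cite{DM,JY}.

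Without a product structure there is only one measure, and much less is known. Fakhruddin \cite{Fak14} treated very general endomorphisms of $\bP^r_\C$, and Xie \cite{Xie} treated lifts of Frobenius. Gauthier and Taflin \cite{GT} bounded the number of preperiodic points on subvarieties of bounded degree, outside a hypersurface, for general regular polynomial maps. The closest result to ours is due to Dujardin, Favre and Ruggiero \cite{DFR}. They prove both conjectures for a regular polynomial endomorphism of $\bA^2$ and a curve having a point at infinity which is not eventually superattracting. The analogous problem for H\'enon maps is solved in \cite{GZ}.

\begin{remark}
The regular polynomial endomorphisms of $\bA^r$ of degree $d$ form a family of dimension $r\binom{d+r}{r}$, in which the maps \eqref{affine} have codimension $O(d^{r-1})$. For $r\ge2$ each of them has superattracting points at infinity, and $Y$ may meet the hyperplane at infinity only inside the superattracting locus. Our proof is designed for this situation, which is the one left open in \cite{DFR}. We do not settle the conjectures for arbitrary polarized endomorphisms, and we do not treat transcendental coefficients.
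\end{remark}

By Noetherian induction, Theorem~\ref{main} has the following consequence.

\begin{corollary}
Let $f$ be a monic endomorphism of $\bP^r$ and $V\subset\bP^r$ a closed subset, both defined over $\Qbar$. There are $\epsilon>0$ and finitely many preperiodic subvarieties of $V$ whose union contains every $x\in V(\Qbar)$ with $\hhat_f(x)<\epsilon$.
\end{corollary}

Here is an outline of the argument. Suppose that $Y$ satisfies (iii) and is not preperiodic, and let $X$ be a smallest periodic subvariety containing an iterate of $Y$. The valuations $v$ on $X$ with $f_*v=dv$ and finite log discrepancy form a finite polyhedral complex $\Sigma$, and they can be extracted by equivariant blow-ups. This gives a model of $X$ on which $Y$ meets a totally invariant divisor $E$. The components of the intersection are not contained in the centre of any other element of $\Sigma$, and one of them is preperiodic.

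The orders of contact of $f^n(Y)$ along these components define, in the limit, nontrivial valuations on $E$. We show that these are \emph{thick}: vanishing to high order imposes many linear conditions on sections. Otherwise a definite part of a level set of the Green function on $f^n(Y)$ would have few itineraries under $f$. The box principle would then produce a section too small for the product formula. On the other hand, a thick family of valuations is fixed by $f$, and its centre is the centre of an element of $\Sigma$. This contradicts the choice of the model.

Several ingredients have precedents. The harmonicity of the Green function on a curve of height zero is the starting point of \cite{DFR}. That thickness forces total invariance may be viewed as a relative of Lopes' characterization of polynomials \cite{Lop}, and our count of itineraries is in the spirit of Gromov \cite{Gro}. The dynamics on valuations goes back to Favre and Jonsson \cite{FJ}, and recurrence in the Zariski topology was studied by Gignac \cite{Gig}. We use the trace of $f$ as one uses a Frobenius splitting; compare \cite{Knu}. Log Calabi-Yau boundaries built from ramification divisors are the subject of Luo--Meng \cite{LM} and Yoshikawa \cite{Yos}, and the latter also uses invariant measures on valuations. We give a direct construction of the boundary that we need.

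Section~\ref{sec:val} concerns thick families of valuations. In Section~\ref{sec:fixed} we describe $\Sigma$, and in Section~\ref{sec:model} we build the model adapted to $Y$. Section~\ref{sec:level} introduces measures on the level sets of the Green function, and Section~\ref{sec:entropy} contains the entropy estimate. Theorem~\ref{main} is proved in Section~\ref{sec:end}.

\section{Dynamics on valuations}\label{sec:val}

Varieties are defined over $\Qbar\subset\C$. Valuations are real valued and trivial on $\Qbar$. The letter $C$ denotes a constant which may change from line to line.

\subsection{Notation}
A \emph{system} is a normal projective variety $W$ of dimension $N\ge1$, with an endomorphism $f$ and an ample base point free line bundle $L$ such that $f^*L\cong L^{\otimes d}$. Thus $f$ is finite of degree $d^N$. Let $R=\bigoplus R_k$, where $R_k=H^0(W,L^{\otimes k})$, and let $\tr:R_{dk}\to R_k$ be the trace of $f$ divided by $d^N$, so that $\tr\circ f^*=\mathrm{id}$.

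A valuation $v$ of $\Qbar(W)$ is evaluated on sections by trivializing $L$ at its centre. Put $f_*v=v\circ f^*$ and
\[
c(v;k,\lambda)=\dim R_k/\{s\in R_k:v(s)\ge\lambda\}.
\]
This is nondecreasing in $k$ and in $\lambda$. We say that $v$ is
\begin{itemize}
\item \emph{bounded} if $v\le Ck$ on $R_k\setminus\{0\}$ for all $k$;
\item \emph{fixed} if $f_*v=dv$;
\item \emph{unsplit} if $f_*v'=f_*v$ implies $v'=v$.
\end{itemize}
These notions depend only on the function field. Quasi-monomial valuations are bounded. If $v$ is unsplit, then
\begin{equation}\label{trace}
(f_*v)(\tr s)\ge v(s).
\end{equation}

For a nonzero rational $N$-form $\xi$, put $A_v(\xi)=A_{\widetilde W}(v)+v(\dv\xi)$. Here $\widetilde W$ is any resolution and $A_{\widetilde W}$ is the log discrepancy of \cite[Section~5]{JM}. For pluriforms, put $A_v(a\xi^m)=v(a)+mA_v(\xi)$. The function $v\mapsto A_v(\xi)$ is lower semicontinuous, and it is the limit of its values at the quasi-monomial retractions of $v$. The ramification formula gives
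\begin{equation}\label{ramif}
A_v(f^*\xi)=A_{f_*v}(\xi)
\end{equation}
for quasi-monomial $v$. It also holds for unsplit $v$: apply semicontinuity to the images of the retractions of $v$, and to lifts of the retractions of $f_*v$, which converge to $v$.

Let $\cU$ be the compact space of nonprincipal ultrafilters on $\N$, with the shift $\sigma$. We give it an invariant probability measure obtained as a weak limit of the uniform measures on $\{1,\dots,n\}$. Limits along $\omega\in\cU$ are denoted $\lim_\omega$.

\subsection{Thick families}
Let $\sigma$ be a measure preserving map of a space $\Omega$ of finite positive measure. Consider a measurable family $(v_\omega)_{\omega\in\Omega}$ of nontrivial valuations with $f_*v_\omega=e(\omega)v_{\sigma\omega}$, and put $e_m(\omega)=\prod_{j<m}e(\sigma^j\omega)$. We call the family \emph{thick} if, for almost every $\omega$, we have $e_m(\omega)=d^{m+o(m)}$ and, for every $\eta>0$ and all large $m$,
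\begin{equation}\label{thick}
c(v_\omega;d^{m+\ell},d^{m+\ell})\ge d^{Nm-\ell},\qquad\text{where }\ell=\lceil\eta m\rceil.
\end{equation}
A family of nontrivial bounded valuations with $e\equiv d$ is thick.

\begin{proposition}\label{unsplit}
Almost every member of a thick family is unsplit. In particular, a bounded fixed valuation is unsplit.
\end{proposition}

\begin{proof}
Suppose that $v'\ne v$ and $f_*v'=f_*v$. By the approximation theorem some rational function has $v'<v$. Multiplying it by a suitable element of $f^*R$, we get a section $t$ with $v'(t)<v(t)$. So if the proposition fails, there is $Q>1$ such that, for a set of $\omega$ of positive measure, there are $v'$ and $t$ with
\[
f_*v'=f_*v_\omega,\qquad \deg t\le Q,\qquad Q^{-1}\le v_\omega(t)\le Q,\qquad v'(t)\le(1-Q^{-1})v_\omega(t).
\]
Fix a typical $\omega$ in this set, and call $i$ \emph{good} if $\sigma^i\omega$ lies in it too. By the ergodic theorem there is $\rho>0$ such that at least $\rho m$ integers $i<m/2$ are good, for all large $m$. Write $v_i=f^i_*v_\omega$ and $c_i=c(v_i;\cdot,\cdot)$.

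Choose $b_1,\dots,b_{d^N}\in R_{dk_0}$ linearly independent over $f^*R$. The subspace $\bigoplus b_jf^*R_{k-k_0}$ has codimension $O(k^{N-1})$ in $R_{dk}$. Hence
\[
M=\bigoplus_j b_j\,f^*\{s\in R_{k-k_0}:v_{i+1}(s)\ge\lambda\}
\]
has codimension at most $d^Nc_{i+1}(k,\lambda)+Ck^{N-1}$. Every valuation whose image under $f_*$ is $v_{i+1}$ is at least $\lambda$ on $M$.

Let $i$ be good. Take $t$ and $v'$ for $\sigma^i\omega$, and rescale $v'$ so that $f_*v'=v_{i+1}$. Put $j=\lceil\lambda/v_i(t)\rceil$, and assume that
\begin{equation}\label{range}
jQ\le k,\qquad \lambda\ge2Q^2e_i(\omega).
\end{equation}
Then $jv'(t)\le\lambda-\lambda/2Q$. Choose a section $x$ with $v'(x)=0$, of degree such that $t^jxf^*R_{k/d}\subset R_{dk}$; we only use $k$ divisible by $d$. On this subspace $v_i\ge\lambda$, and $t^jxf^*s\in M$ implies $v_{i+1}(s)\ge\lambda/2Q$. Therefore
\begin{equation}\label{loss}
c_i(dk,\lambda)\le d^Nc_{i+1}(k,\lambda)-\mathbf 1_{i\text{ good}}\;c_{i+1}(k/d,\lambda/2Q)+Ck^{N-1}.
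\end{equation}

Fix $q$ with $d^q\ge2Q$. Let $\eta$ be small, $m$ large and $\ell=\lceil\eta m\rceil$. For $0\le a\le\ell$ and $0\le i\le\lceil m/2\rceil$, put
\[
z_i(a)=d^{-N(m-i)}\,c_i(d^{m+2\ell+a-i},d^{m+\ell+a}).
\]
Since $e_i=d^{i+o(m)}$, condition \eqref{range} holds in this range, and \eqref{loss} becomes
\[
z_i(a)\le z_{i+1}(a)-\mathbf 1_{i\text{ good},\,a\ge q}\;d^{-N}z_{i+1}(a-q)+d^{-m/3}.
\]
Together with \eqref{thick}, this gives $\frac12d^{-\ell}\le z_i(a)\le Cd^{3N\ell}$. As $z_i(a)$ is nondecreasing in $a$,
\[
\sum_{a=q}^\ell\log\frac{z_i(a)}{z_i(a-q)}\le q(3N+2)\ell\log d.
\]
So for each $i$, at least $\ell/2$ values of $a\in[q,\ell]$ satisfy $d^{-N}z_{i+1}(a-q)\ge\beta z_{i+1}(a)$, where $\beta=d^{-N-4q(3N+2)}$. Some $a$ has this property for at least $\rho m/2$ good values of $i$. For that $a$,
\[
d^{-\ell}\le z_0(a)\le C(1-\beta)^{\rho m/2}d^{3N\ell}+md^{-m/3}.
\]
Since $\beta$ and $\rho$ do not depend on $\eta$, this is false for small $\eta$ and large $m$.
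\end{proof}

\subsection{Thick families are fixed}
In this subsection $(X,f,L)$ is a system which carries a fixed unsplit valuation $w$ with residue field $\Qbar$. We let $W$ be either $X$, or the normalization of a prime divisor $E\subset X$ of positive dimension with $f^{-1}(E)=E$.

\begin{proposition}\label{rigid}
Almost every member of a thick family on $W$ is fixed.
\end{proposition}

\begin{proof}
Let $R$ be the section ring of $X$, and let $I\subset R$ be $0$ or the ideal of $E$. We view $v_\omega$ as a function on $R$ which is infinite on $I$. The normalized trace commutes with restriction to $E$. By Proposition~\ref{unsplit}, inequality \eqref{trace} therefore holds on $R$ for almost every $v_\omega$.

For each $k$, and each value $\alpha$ taken by $w$ on $R_k$ but not on $I_k$, consider the set $S=\{s\in R_k:w(s)=\alpha\}$. Two elements of $S$ are proportional up to terms with $w>\alpha$. So one element from each $S$ gives a basis of $R_k/I_k$. If $s_1,\dots,s_{d^m}\in S$, their product is a nonzero multiple of $f^{m*}s_1$ up to terms of larger $w$-value. Applying \eqref{trace} to $w$ and to $v_\omega$, we get
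\begin{equation}\label{convex}
s=\tr^m(s_1\cdots s_{d^m})\in S,\qquad e_m(\omega)\,v_{\sigma^m\omega}(s)\ge\sum_jv_\omega(s_j).
\end{equation}

Let $h_S(\omega)=\max_Sv_\omega$. By \eqref{convex}, $e(\omega)h_S(\sigma\omega)\ge d\,h_S(\omega)$. Thus $\{h_S>0\}$ is invariant up to a null set. On it, the function $\log\bigl(e\cdot(h_S\circ\sigma)/(d\,h_S)\bigr)$ is nonnegative, and its Birkhoff sums are $o(m)$ along return times to sets where $h_S$ is bounded. So it vanishes almost everywhere. For almost every $\omega$ some $h_S(\omega)$ is positive. Dividing $v_\omega$ by the first such value, we may assume that $e\equiv d$ and that every $h_S$ is invariant.

Now consider
\[
P_\omega=\{(a,b)\in\R^2:\ v_\omega(s)\ge a\text{ and }v_{\sigma\omega}(s)\ge b\text{ for some }s\in S\}.
\]
A valuation takes finitely many values on $R_k/I_k$, so $P_\omega$ is a finite union of closed quadrants. By \eqref{convex}, $P_{\sigma^m\omega}$ contains the average of any $d^m$ points of $P_\omega$. In particular $P_\omega\subset P_{\sigma\omega}$, so these sets are equal almost everywhere. It follows that $P_\omega$ is convex, and hence a single quadrant. Thus some $s_S\in S$ has $v_\omega(s_S)=v_{\sigma\omega}(s_S)=h_S(\omega)$.

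For either valuation, the value of a combination $\sum c_Ss_S$ is the least $h_S$ with $c_S\ne0$. Otherwise the terms of least value would add up to an element of one of their sets $S$ with value greater than $h_S$. Hence $v_{\sigma\omega}=v_\omega$.
\end{proof}

\begin{lemma}\label{centre}
Let $v$ be a nontrivial fixed unsplit valuation on $W$. There is a bounded fixed valuation of finite log discrepancy with the same centre.
\end{lemma}

\begin{proof}
Let $Z$ be the centre, $c$ its codimension, and $(\cO,\fm)$ the local ring of $W$ along $Z$. We have $f^{-1}(Z)=Z$, because every component of $f^{-1}(Z)$ is the centre of an extension of $f_*v$. Let $l(\lambda)$ be the length of $\cO/\{v\ge\lambda\}$. Choose a basis $b_j\in\cO$ of $\Qbar(W)$ over $f^*\Qbar(W)$. Using the dual basis for the trace form and \eqref{trace}, we see that $v(\sum b_jf^*a_j)\ge d\lambda+C$ implies $v(a_j)\ge\lambda$ for all $j$. The residue degree of $\cO$ over $f^*\cO$ is $d^{\dim Z}$, so $l(d\lambda+C)\ge d^c\,l(\lambda)$. Hence $l(\lambda_0d^m)\ge d^{cm}$ for some $\lambda_0$ and all $m$.

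Let $u_0$ be a divisorial valuation with centre $Z$. Take $0\ne a\in\fm$, choose $j$ with $jv(a)\ge\lambda_0$, and put $s=f^{m*}a^j$. The ideal $\{v\ge\lambda_0d^m\}$ contains $s$ and $\fm^M$ for some $M=O(d^m)$. By the theorems of Izumi and Rees \cite{Rees}, the Rees valuations of $\fm$ are $O(u_0)$, and the integral closure of $\fm^i$ lies in $\fm^{i-C}$. Thus $(\fm^M:s)\subset\fm^{M-Cu_0(s)}$, and
\[
d^{cm}\le\operatorname{length}\cO/(s,\fm^M)=\operatorname{length}\,(\fm^M:s)/\fm^M\le Cu_0(s)M^{c-1}.
\]
So $d^{-m}u_0(f^{m*}a)$ is bounded below by a positive constant.

For $\omega\in\cU$ put $u_\omega=\lim_\omega d^{-m}f^m_*u_0$. These are bounded valuations with centre $Z$, and $f_*u_\omega=du_{\sigma\omega}$. Almost all are fixed, by Proposition~\ref{rigid}. Finally, let $\xi$ be a top form and $J=f^*\xi/\xi$. By \eqref{ramif},
\[
A_{f^m_*u_0}(\xi)=A_{u_0}(\xi)+\sum_{i<m}u_0(f^{i*}J)=O(d^m),
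\]
so $A_{u_\omega}(\xi)<\infty$ by semicontinuity.
\end{proof}

\section{The fixed valuations of a monic endomorphism}\label{sec:fixed}

Let $f$ be monic, and let $X$ be the normalization of a subvariety $X_0\subset\bP^r$ of dimension $N\ge1$ with $f(X_0)=X_0$. With the pullback of $\cO(1)$, it is a system. Iterates of $f$ are again monic.

\subsection{Degeneration to the power map}\label{sub:deg}
Take integers $\theta_i\ge0$ with $\theta_{i-1}>d\theta_i$. Let $\cX\to\bA^1$ be the normalization of the closure of $X_0\times\bG_m$ in $\bP^r\times\bA^1$, for the embedding given by $x'_i=z^{-\theta_i}x_i$. By \eqref{monic},
\[
z^{-d\theta_i}F_i(x)\equiv (x'_i)^d\pmod z.
\]
So $(x,z)\mapsto(f(x),z^d)$ extends to a finite endomorphism of $\cX$. It permutes the components of the central fibre $\cX_0$, of which there are at most $\deg X_0$. Each component gives a valuation with $v(z)=1$, which we restrict to $\Qbar(X)$ and call a \emph{$\theta$-valuation}. We replace $f$ once and for all by its iterate of order $(\deg X_0)!$. Then every $\theta$-valuation is fixed.

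On each component of $\cX_0$ there are $N+1$ coordinates $(x'_i)_{i\in I}$ whose ratios generate a field of transcendence degree $N$. So $v$ extends the monomial valuation with weights $(\theta_i)_{i\in I}$. If $\xi_I$ is the wedge product of the forms $\dlog(x_i/x_{i_0})$ for $i\in I\setminus\{i_0\}$, then $A_v(\xi_I)=0$.

Fix a resolution of $X$, and a simple normal crossing divisor on it which contains the divisors of the nonzero $x_i$ and of finitely many rational functions $a$. The numbers $v(x_i/x_{i_0})$ and $v(a)$ are linear in the values of $v$ on the components through its centre. Hence, for $\theta$ outside finitely many hyperplanes:
\begin{equation}\label{generic}
\begin{array}{l}\text{the centre of each $\theta$-valuation $v$ is a closed point,}\\ \text{and each $a$ with $v(a)=0$ is a unit at that point.}\end{array}
\end{equation}

\subsection{A Calabi-Yau boundary}

\begin{proposition}\label{CY}
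There is a rational $m$-canonical form $\Xi$ on $X$, for some $m\ge1$, with $\dv\Xi=-m\Delta$ and $\Delta\ge0$, such that the following hold.
\begin{enumerate}
\item[(a)] Let $\psi:\Qbar(X)^*/\Qbar^*\to\R$ be a homomorphism with $\psi\circ f^*=d\psi$ and $|\psi(s/s')|\le Ck$ for nonzero $s,s'\in R_k$. Let $A$ be a real function on nonzero rational $N$-forms with $A(a\xi)=\psi(a)+A(\xi)$ and $A\circ f^*=dA$. Extend it by $A(a\xi^m)=\psi(a)+mA(\xi)$. Then $A(\Xi)=0$.
\item[(b)] The pair $(X,\Delta)$ is log canonical.
\end{enumerate}
\end{proposition}

\begin{proof}
First we show that a resolution $\widetilde X$ has no holomorphic $1$-forms. Otherwise $f^*$ has an eigenform, with nonzero eigenvalue. Let $v$ be a $\theta$-valuation centred at a closed point of $\widetilde X$. The order of the form at $v$, as a logarithmic form, is positive. It is multiplied by $d$ under $f^*$, which is absurd.

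So $\Cl(X)$ is finitely generated. The class of an effective divisor $G$ has norm $O(\deg G)$, since $G$ is contained in the divisor of a section of degree $O(\deg G)$. The operator $B=d^{-1}f^*$ on $\Cl(X)_\R$ and its inverse $d^{1-N}f_*$ preserve effectivity and degree. Hence the powers $B^j$, $j\ge0$, are dense in a compact group.

Let $\Ram$ be the ramification divisor of $f$. It is nonzero, since $f^*x_i=x_i^d$ on $X$ for the first coordinate which is not zero on $X$. From $K_X=f^*K_X+\Ram$ we get
\[
-K_X=\sum_{j\ge1}d^{-j}B^{-j}\Ram\quad\text{in }\Cl(X)_\R.
\]
This class lies in the closure of the convex cone spanned by the $B^j\Ram$, $j\ge0$. A supporting linear form which vanishes on it vanishes on all $B^{-j}\Ram$, and so on the whole cone. Thus $-K_X$ is in the relative interior of the cone. Hence $-K_X\sim_\Q\Delta=\sum_jc_jf^{j*}\Ram$, a finite sum with rational $c_j\ge0$. This defines $\Xi$. Comparing degrees gives $\sum c_jd^j=1/(d-1)$.

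(a) Extend $\dv a\mapsto\psi(a)$ to a linear form on Weil divisors. By the bound on classes and the hypothesis on $\psi$, it is $O(\deg G)$ on effective divisors $G$. Replacing it by a Banach limit of $d^{-n}\psi(f^{n*}G)$, we may assume that $\psi(f^*G)=d\psi(G)$. The number $a_0=A(\xi)-\psi(\dv\xi)$ does not depend on $\xi$. From $\dv f^*\xi=f^*\dv\xi+\Ram$ we get $\psi(\Ram)=(d-1)a_0$. Thus $\psi(\Delta)=a_0$ and $A(\Xi)=m(a_0-\psi(\Delta))=0$.

(b) Write $\Xi=a_I\xi_I^m$ whenever $\xi_I$ is defined and nonzero, and choose $\theta$ satisfying \eqref{generic} for the functions $a_I$. Consider a component of $\cX_0$, with its valuation $v$ and its index set $I$. By (a), $v(a_I)=A_v(\Xi)=0$. So $a_I$ restricts to a nonzero constant on the component. The form $\Xi\wedge(\dlog z)^m$ therefore has a pole of order $m$ there. Its residue is a constant times the $m$-th power of a wedge product of logarithmic differentials, so it has poles of order at most $m$ on every model.

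By inversion of adjunction \cite{Kaw}, the pair $(\cX,\cX_0^{\rm red}+\overline{\Delta\times\bG_m})$ is log canonical near $\cX_0$. The locus where it is not log canonical is closed and $\bG_m$-invariant, so it is empty.
\end{proof}

\subsection{The complex $\Sigma$}
On a log resolution, the valuations with $A_v(\Xi)=0$ are exactly the monomial valuations along the components where $\Xi$ has a pole of order $m$; see \cite[Section~5]{JM}. They form a finite rational cone complex $\Sk$, on which $v\mapsto v(a)$ is integral and piecewise linear for each rational function $a$. Choose finitely many $a_i$ whose values separate the points of $\Sk$.

Let $\Sigma\subset\Sk$ be the set of fixed valuations, including the trivial one. By \eqref{ramif}, it is defined in $\Sk$ by the equations
\begin{equation}\label{Sigma}
v(f^*\Xi/\Xi)=0,\qquad v(f^*a_i)=d\,v(a_i).
\end{equation}
So $\Sigma$ is a finite union of rational cones. Its members are unsplit by Proposition~\ref{unsplit}. By Proposition~\ref{CY}(a), it contains every bounded fixed valuation of finite log discrepancy.

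Since $\Sigma$ contains all $\theta$-valuations, it contains a cone of dimension $N$. A point $w$ of this cone with rationally independent coordinates has residue field $\Qbar$. Hence Proposition~\ref{rigid} and Lemma~\ref{centre} apply to every \emph{model} of $X$, meaning a system $X'$ with an equivariant birational morphism to $X$.

\begin{proposition}\label{thickcentre}
Let $X'$ be a model. Let $W$ be $X'$, or the normalization of a prime divisor $E\subset X'$ of positive dimension with $\ord_E\in\Sigma$. For almost every member of a thick family on $W$, the image in $X'$ of its centre is the centre of a nontrivial element of $\Sigma$.
\end{proposition}

\begin{proof}
By Propositions~\ref{unsplit} and~\ref{rigid} and Lemma~\ref{centre}, it suffices to treat a nontrivial bounded fixed valuation $u$ on $W$ of finite log discrepancy. If $W=X'$, then $u\in\Sigma$.

Otherwise let $Z\subset E$ be the centre of $u$. By Lemma~\ref{ideals} below, there is an effective Cartier divisor $D\supset E$ with $f^*D=dD$ on some higher model. The statement on a higher model implies the one on $X'$, so we may assume that $D$ lives on $X'$. Let $\tau$ be a local equation of $D$ along $Z$ and $b=\ord_E\tau$. Put
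\[
\psi(a)=b^{-1}u\bigl((a^b\tau^{-\ord_Ea})|_E\bigr),\qquad A(\xi)=\psi(a)+A_u\bigl(\Res_E(\xi/a)\bigr),
\]
where in the second formula $\xi/a$ has a simple pole along $E$. Since $f^*\tau/\tau^d$ is a unit along $Z$, we have $\psi\circ f^*=d\psi$, and then $A\circ f^*=dA$ by \eqref{ramif}. The growth condition on $\psi$ holds because $\ord_E$ and $u$ are bounded. Proposition~\ref{CY}(a) gives $A_u(\Res_E\Xi)=0$ and $\psi(f^*\Xi/\Xi)=0$.

Thus, on a log resolution, $u$ is monomial in the restrictions to $E$ of components $G_j$ along which $\Xi$ has a pole of order $m$. Let $u_\epsilon\in\Sk$ have weight $1$ on $E$ and weight $\epsilon u(G_j|_E)$ on $G_j$. For small $\epsilon>0$, on the finitely many functions in \eqref{Sigma}, $u_\epsilon$ agrees with a linear combination of $\ord_E$ and $\psi$. Both satisfy \eqref{Sigma}. So $u_\epsilon\in\Sigma$, and its centre is $Z$.
\end{proof}

\subsection{Equivariant blow-ups}
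A nonzero ideal sheaf $\fa$ on a model is \emph{invariant} if $f^*\fa$ and $\fa^d$ have the same integral closure. Then $f$ lifts to the normalized blow-up of $\fa$. There $\fa$ defines an effective Cartier divisor $D$ with $f^*D=dD$; we call such divisors \emph{invariant} too. The blow-up is a model, polarized by a multiple of $kL-D$ for large $k$.

The components $G$ of an invariant divisor $D$ are permuted by $f$, and the valuations $\ord_G/\ord_G(D)$ form a thick family indexed by a finite set. By Proposition~\ref{rigid}, they belong to $\Sigma$.

\begin{lemma}\label{ideals}
There is a model $X_1$ with invariant divisors $Z_1,\dots,Z_q$ such that $v\mapsto(v(Z_1),\dots,v(Z_q))$ is injective on $\Sigma$.
\end{lemma}

\begin{proof}
Finitely many sections on $X$ separate the points of $\Sigma$. So it suffices, given a section $t$, to find an invariant ideal whose values on $\Sigma$ are a positive multiple of those of $t$. Subdivide $\Sigma$ into rational cones, each inside a cone of $\Sk$, on which $v\mapsto v(t)$ is linear. Let $v_i=\ord_{E_i}$ span the rays, and put
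\[
\fa_\lambda=\{s\in\cO_X:v_i(s)\ge\lambda v_i(t)\text{ for all }i\}\qquad(\lambda\in\N).
\]
The function $v\mapsto v(s)$ is concave on each cone for every section $s$, and $\fa_\lambda$ contains $t^\lambda$. Hence $v(\fa_\lambda)=\lambda v(t)$ on $\Sigma$.

The $E_i$ are log canonical places of $(X,\Delta)$. So they appear on a crepant $\Q$-factorial dlt model $(\widehat X,\widehat\Delta)$ \cite[Section~1.4]{Kol}. Put $G=\epsilon\sum v_i(t)E_i$ with $\epsilon>0$ small and rational. We use Birkar's theorem \cite[Theorem~1.1]{Bir}: if $(\widehat X,B+G)$ is log canonical, $B,G\ge0$, $G$ is $\Q$-Cartier and $K_{\widehat X}+B+G\sim_\Q0$ over $X$, then $(\widehat X,B)$ has a Mori fibre space or a good minimal model over $X$. Take $B=\widehat\Delta-G$. As $\widehat X\to X$ is birational, the second case occurs, and so $\bigoplus\fa_\lambda$ is finitely generated.

Choose $\lambda$ with $\fa_{j\lambda}=\fa_\lambda^j$ for all $j$. The $v_i$ are fixed, so $f^*\fa_\lambda\subset\fa_{d\lambda}$. They are unsplit, so the $j$-th coefficient of the characteristic polynomial under $f$ of a section of $\fa_{d\lambda}$ lies in $\fa_{j\lambda}$. Hence $\fa_\lambda^d$ is integral over $f^*\fa_\lambda$.
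\end{proof}

\section{A model adapted to a subvariety of height zero}\label{sec:model}

From now on we suppose that $Y_0\subset\bP^r$ satisfies condition (iii) of Theorem~\ref{main} and is not preperiodic. Then $p=\dim Y_0\ge1$. Let $X_0$ be a periodic subvariety of least dimension $N$ containing an iterate of $Y_0$. Since $Y_0$ is not preperiodic, $N>p$. After replacing $f$ and $Y_0$ by iterates, we have $Y_0\subset X_0=f(X_0)$, and Section~\ref{sec:fixed} applies.

Choose a subvariety of $X$ above $Y_0$. None of its iterates lies in a proper periodic subvariety. In particular, it has a strict transform on each blow-up along invariant ideals.

\subsection{Heights}\label{sub:heights}
We use the canonical adelic metrics of \cite{Zh95b}, over a number field $K$ of definition for all the data. Let $D$ be an invariant divisor on a model, and let $g_{\mathfrak p}=-\log\|1_D\|_{\mathfrak p}$ be its canonical Green function at the place $\mathfrak p$. It is bounded below and satisfies $g_{\mathfrak p}\circ f=dg_{\mathfrak p}$, so $g_{\mathfrak p}\ge0$. If $k_0L\pm D$ are ample, their canonical metrics are nef. Hence, outside $D$,
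\begin{equation}\label{hD}
0\le\hhat_D\le k_0\hhat_L.
\end{equation}
The first inequality shows that (iii) passes to strict transforms.

By Zhang's inequalities \cite[Theorem~1.10]{Zh95b}, a subvariety $V$ satisfies (iii) if and only if $\overline L^{\dim V+1}\cdot V=0$. For $V\not\subset D$ of dimension $j$, the induction formula for heights \cite{CLT} gives
\begin{equation}\label{induction}
\overline L^{j}\cdot(V\cap D)+\sum_{\mathfrak p}N_{\mathfrak p}\int_Vg_{\mathfrak p}\,c_1(\overline L)_{\mathfrak p}^{j}=\overline D\cdot\overline L^{j}\cdot V\le k_0\,\overline L^{j+1}\cdot V.
\end{equation}
Here the $N_{\mathfrak p}$ are the weights in the product formula, and every term is nonnegative. In particular, if $V$ satisfies (iii), so does each component of $V\cap D$.

\subsection{The model}
Given a model $X'$, let $Y$ be the normalization of the strict transform of our subvariety, and let $\varphi_n:Y\to X'$ be the natural map followed by $f^n$.

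\begin{proposition}\label{model}
There are a model $X'$, an invariant divisor $D$ and a component $E$ of $D$ with the following properties, where the $y_i$ are the components of $\varphi_0^*D$.
\begin{enumerate}
\item[(a)] Each $\varphi_n(y_i)$ lies in $E$, and the only elements of $\Sigma$ whose centres contain $\varphi_n(y_i)$ are the multiples of $\ord_E$.
\item[(b)] There is a component $y_1$ such that $\varphi_0(y_1)$ is preperiodic.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $X_1$ and $Z_1,\dots,Z_q$ from Lemma~\ref{ideals}. The values of a valuation on the $Z_j$ form its \emph{vector}, a point of $\R_{\ge0}^q$.

\emph{Step 1.} Let $j$ be maximal such that $Y_0$ meets $\Lambda=\{x_0=\dots=x_j=0\}$. The intersection avoids $\{x_{j+1}=0\}$, so it is finite. Choose positive integers $\theta_0,\dots,\theta_j$ with $\theta_{i-1}>d\theta_i$, and a common multiple $a$. Let $\fb$ be the ideal sheaf generated by the $x_i^{a/\theta_i}$, $i\le j$. By \eqref{monic}, $F_i-x_i^d$ has weight greater than $d\theta_i$. Therefore $\fb$ is invariant, and over $\Lambda\setminus\{x_{j+1}=0\}$ the map $f$ raises the homogeneous coordinates $(x_i/x_{j+1})^{a/\theta_i}$ of the exceptional fibres to the power $d$. Let $X_2$ be the normalized blow-up of $X_1$ along $\fb$.

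Let $y_1$ be a component of the divisor defined by $\fb$ on the normalized blow-up of $Y_0$ along $\fb$. It lies over a point and has a finite map to $\bP^j$. So at least $p$ of the homogeneous coordinates are nonzero on it. For these $p$ indices, $\ord_{y_1}(x_i)$ is proportional to $\theta_i$. Fix a log resolution of the strict transform of $Y_0$ in $X_1$ and of the divisors of the nonzero $x_i$ on it. As for \eqref{generic}, if $\theta$ avoids finitely many hyperplanes, the centre of $\ord_{y_1}$ on this resolution is a point. Fix such a $\theta$. Then $y_1$ maps to a point of $X_1$.

In $X_2$, the image of $y_1$ lies in a component of an invariant divisor. That component belongs to $\Sigma$, so its vector is nonzero. Hence the vector of $y_1$ is nonzero too.

\emph{Step 2.} Resolve the strict transform of $Y_0$ in $X_2$ so that $\sum Z_j$ has simple normal crossing support. Let $\Gamma$ be the cone complex of this divisor. The vector defines a map $\pi:\Gamma\to\R^q_{\ge0}$ which is linear on cones. Choose a smooth projective subdivision of $\R_{\ge0}^q$ in which the image of each cone of $\Gamma$ is a union of cones. It is the fan of the blow-up of a monomial ideal. Let $X'$ be the normalized blow-up of $X_2$ along the corresponding ideal of monomials in the $Z_j$, which is invariant.

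A prime divisor of $Y$ with nonzero vector appears on the induced toroidal modification of the resolution. So it corresponds to a ray of the subdivision of $\Gamma$ by the cells $\gamma\cap\pi^{-1}(\tau)$. Suppose this ray lies in the relative interior of $\gamma$ and maps to the relative interior of $\tau$. Then $\tau\subset\pi(\gamma)$, and the smallest cell containing the ray has dimension at least $\dim\tau$. Hence $\tau$ is a ray.

Let $\tau_1$ be the ray containing the vector of $y_1$, and let $D$ be the pullback of the toric divisor of $\tau_1$. It is invariant. The components $y_i$ of $\varphi_0^*D$ are the prime divisors of $Y$ with nonzero vector in $\tau_1$. Since $f^*Z_j=dZ_j$, the generic point of each $\varphi_n(y_i)$ lies over the torus orbit of $\tau_1$. So an element of $\Sigma$ whose centre contains $\varphi_n(y_i)$ has its vector in $\tau_1$. By Lemma~\ref{ideals}, all such elements are proportional. The components of $D$ through the $\varphi_n(y_i)$ are among them, so there is just one, which we call $E$. This proves (a).

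\emph{Step 3.} By \eqref{induction}, $\varphi_0(y_1)$ satisfies (iii). Its image in $X_1$ is thus a preperiodic point. So some $\varphi_n(y_1)$ lies in the fibre of $X'\to X_1$ over a periodic point. The generators of the two ideals that we blew up give a finite map from this fibre to a product of two projective spaces. After rescaling coordinates, it semiconjugates an iterate of $f$ to a power map. By the Bogomolov theorem for tori \cite{Zh95a}, the image of $\varphi_n(y_1)$ is the closure of a torsion coset in a torus orbit. It is therefore preperiodic, and (b) follows because the map is finite.
\end{proof}

We fix this model, with a very ample polarization $L$ and section ring $R$. For a section $s$ we put
\[
v_{n,i}(s)=\ord_{y_i}(\varphi_n^*s).
\]

\section{Measures on the level sets of the Green function}\label{sec:level}

We work at the place given by $\Qbar\subset\C$. Let $g\ge0$ be the Green function of $D$, and let $T$ and $T'$ be the curvature currents of $L$ and $k_0L+D$. They are positive and have continuous potentials. We use the same letters for their pullbacks to a resolution of $Y$, and put
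\[
S=\frac{T^{p-1}}{D\cdot L^{p-1}\cdot Y},\qquad \mu=\frac{T^p}{L^p\cdot Y}.
\]
By \eqref{hD}, a generic small sequence on $Y$ is small for every polarization $kL+D$ with $k\ge k_0$. By Yuan's theorem \cite[Theorem~3.1]{Yuan}, its Galois orbits equidistribute to the normalized top power of each of the curvature currents. So these measures all equal $\mu$. Expanding in $k$ gives $c_1(\overline D)\wedge S=\mu$. The averages of $g$ over the Galois orbits tend to $0$, so $\mu$ is supported in $\{g=0\}$. Consequently
\begin{equation}\label{null}
T\wedge S=T'\wedge S=0\quad\text{on }\{g>0\}.
\end{equation}

For $t>0$ put
\[
\nu_t=\mu-dd^c\min(g,t)\wedge S.
\]
It vanishes on $\{g<t\}$, where $dd^cg=c_1(\overline D)$, and on $\{g>t\}$. It is positive by \eqref{null}, since $\max(-g,-t)$ is $T'$-plurisubharmonic. So $\nu_t$ is a probability measure on $\{g=t\}$. Integration by parts gives the Jensen formula
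\begin{equation}\label{Jensen}
\int u\,d\mu-\int u\,d\nu_t=\int\min(g,t)\,dd^cu\wedge S
\end{equation}
for every $u$ which is plurisubharmonic with respect to a positive current with continuous potentials.

For a section $s$ defined over $K$, put $h(s)=\sum_{\mathfrak p}N_{\mathfrak p}\log^+\sup\|s\|_{\mathfrak p}$.

\begin{lemma}\label{Liouville}
There is a constant $C$ such that, for all $n$, all $t>0$ and all sections $s$ over $K$ with $\varphi_n^*s\ne0$,
\[
\int\log\|\varphi_n^*s\|\,d\nu_t\ge-C\bigl(h(s)+t\max_iv_{n,i}(s)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\mu_{\mathfrak p}$ be the canonical probability measure of $Y$ at $\mathfrak p$. Since $Y$ has height zero,
\[
0\le\overline L^{p}\cdot\dv(\varphi_n^*s)=(L^p\cdot Y)\sum_{\mathfrak p}N_{\mathfrak p}\int\log\|\varphi_n^*s\|_{\mathfrak p}\,d\mu_{\mathfrak p}.
\]
The integral at $\mathfrak p$ is at most $\log^+\sup\|s\|_{\mathfrak p}$. Hence $\int\log\|\varphi_n^*s\|\,d\mu\ge-Ch(s)$ and $\overline L^p\cdot\dv(\varphi_n^*s)\le Ch(s)$. Now apply \eqref{Jensen} to $\log\|\varphi_n^*s\|$. By \eqref{null}, the right side is the integral of $\min(g,t)S$ over $\dv(\varphi_n^*s)$. The components outside $D$ contribute at most $Ch(s)$ in total, by \eqref{induction}. The component $y_i$ contributes at most $Ct\,v_{n,i}(s)$.
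\end{proof}

Embed $X'$ by $L$, and write the Fubini-Study form as $\FS=T+dd^c\chi$ with $\chi$ continuous. Put $a_n(t)=\int\chi\circ\varphi_n\,d\nu_t$. By \eqref{null} and \eqref{Jensen}, for $t_0<t$,
\begin{equation}\label{area}
a_n(t_0)-a_n(t)=\int\bigl(\min(g,t)-\min(g,t_0)\bigr)\,\varphi_n^*\FS\wedge S.
\end{equation}
So the functions $a_n$ are nonincreasing, and they are uniformly bounded.

\section{From height zero to thick families}\label{sec:entropy}

Let $I_E\subset R$ be the ideal of $E$. In this section we are given an index $i$, a nondecreasing sequence $o_n$ which is eventually positive, and an invariant set $\Omega\subset\cU$ of positive measure. We assume that for $\omega\in\Omega$:
\begin{enumerate}
\item[(H1)] $\lim_\omega v_{n,j}(s)/o_n<\infty$ for all $j$ and all sections $s\notin I_E$;
\item[(H2)] $v_\omega=\lim_\omega v_{n,i}/o_n$ is infinite on $I_E$ and defines a nontrivial valuation on $E$;
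\item[(H3)] $e(\omega)=\lim_\omega o_{n+1}/o_n<\infty$.
\end{enumerate}
Then $f_*v_\omega=e(\omega)v_{\sigma\omega}$ on the normalization of $E$, which has dimension $N-1$.

\begin{proposition}\label{entropy}
For almost every $\omega\in\Omega$, every $\eta>0$ and all large $m$, with $\ell=\lceil\eta m\rceil$,
\[
c\bigl(v_\omega;\,d^{m+\ell},\,e_m(\omega)d^\ell\bigr)\ge d^{(N-1)m-\ell}.
\]
\end{proposition}

\begin{proof}
For $\delta>0$ put
\[
\gamma_\delta(\omega)=\sup_{\delta'>0}\lim\nolimits_\omega a_n(\delta'/o_n)-\lim\nolimits_\omega a_n(\delta/o_n).
\]
These functions are bounded and decrease to $0$ with $\delta$. So, for almost every $\omega$, the limit of their Birkhoff averages tends to $0$ with $\delta$. Fix such an $\omega$, and suppose that the inequality fails for some $\eta$ and infinitely many $m$.

We shall choose, in this order, small numbers $\epsilon,\kappa,\delta$, a large $m$ for which the inequality fails, and a small $\delta_0$. Assertions involving $n$ hold for all $n$ in a set belonging to $\omega$. The constants $C$ and $c_0$ do not depend on these choices.

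For $x,x'\in X'(\C)$ with unit lifts $\tilde x,\tilde x'$, put
\[
\rho(x,x')=1-|\langle\tilde x,\tilde x'\rangle|^2,\qquad \rho_m(x,x')=\frac1m\sum_{j<m}\rho(f^jx,f^jx').
\]
Let $M=\lceil2N\kappa^{-1}\log d\rceil$, $k=M(1+d+\dots+d^{m-1})$ and $\lambda=e_m(\omega)d^\ell$. Let $U\subset R_k\otimes\C$ be spanned by the sections with $v_\omega\ge\lambda$. As $k\le d^{m+\ell}$, its codimension $r_0$ is less than $d^{(N-1)m-\ell}$. Put
\[
u_U=\log\sup\{\|s\|:s\in U,\ \sup\|s\|\le1\},\qquad \mathcal A=\{u_U\le-d^{\ell/2}\}\subset X'(\C).
\]

\emph{Step 1: $\mathcal A$ carries a definite mass.} Let $t=\delta/o_{n+m}$ and $\beta=\lambda o_n/(2\ord_{y_i}D)$, and consider
\[
u=\max(u_U\circ\varphi_n,-\beta g)\le0.
\]
It is plurisubharmonic with respect to a multiple of $T+T'$. The elements of $\varphi_n^*U$ vanish along $y_i$ to order at least $\lambda o_n/2$. So $u$ has Lelong number at least $\beta$ along $y_i$, and $dd^cu\wedge S\ge\beta[y_i]\wedge S$ on $\{g>0\}$ by \eqref{null}. Subtracting \eqref{Jensen} at $t/2$ from \eqref{Jensen} at $t$ gives $\int u\,d\nu_t\le-2c_0\beta t$, with $c_0>0$.

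On the support of $\nu_t$ we have $u\ge-\beta t$. Hence $\nu_t\{u\le-c_0\beta t\}\ge c_0$. Since $\lim_\omega\beta t=\delta d^\ell/(2\ord_{y_i}D)$, for large $m$ we obtain
\begin{equation}\label{mass}
\nu_t(\varphi_n^{-1}\mathcal A)\ge c_0.
\end{equation}

\emph{Step 2: $\mathcal A$ has few itineraries.} Suppose that $\mathcal A$ contains $r_0+1$ points $z$ with $\rho_m\ge\kappa$ between any two. Let $P_z\in R_k\otimes\C$ be the product, over $j<m$, of the $M$-th powers of the pullbacks by $f^j$ of unit linear forms dual to $f^jz$. In the metric induced by the Fubini-Study metrics,
\[
|P_z(z)|=1,\qquad |P_z(x)|\le e^{-Mm\rho_m(x,z)/2}.
\]
This metric differs from the canonical one by a factor $e^{O(Mm)}$. Some linear combination of the $P_z$ lies in $U$ and has largest coefficient $1$, say at $z_0$. Its modulus is at most $r_0+1$ everywhere, and at least $1-r_0d^{-Nm}\ge\frac12$ at $z_0$. So $u_U(z_0)\ge-CMm$, which contradicts $z_0\in\mathcal A$ for large $m$.

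Hence there is a set $\cC$ of at most $r_0$ points such that $\rho_m(x,\cC)<\kappa$ on $\mathcal A$. Put $\mathcal A'=\{x:\rho_m(x,\cC)<3\kappa\}$. These sets do not depend on $n$ or on $\delta_0$.

\emph{Step 3: passing to a lower level.} Consider
\[
\Psi=\max\Bigl(0,\ 2\kappa+\frac1{Mm}\log\sum_{z\in\cC}e^{-Mm\rho_m(\cdot,z)}\Bigr).
\]
Since $\log\#\cC\le Mm\kappa$, we have $0\le\Psi\le3\kappa$, with $\Psi\ge\kappa$ on $\mathcal A$ and $\Psi=0$ outside $\mathcal A'$. From $dd^c\rho(\cdot,z)\le C\,\FS$ we get
\[
dd^c\Psi\ge-\frac Cm\sum_{j<m}f^{j*}\FS.
\]
Let $t_0=\delta_0/o_n$, which is less than $t$ for small $\delta_0$. By \eqref{Jensen}, \eqref{area} and \eqref{mass},
\[
\int\Psi\circ\varphi_n\,d\nu_{t_0}\ge c_0\kappa-\frac Cm\sum_{j<m}\bigl(a_{n+j}(t_0)-a_{n+j}(t)\bigr).
\]
We have $t_0\ge\delta_0/o_{n+j}$ and $t\le\delta/o_{n+j}$. So the limit along $\omega$ of the $j$-th difference is at most $\gamma_\delta(\sigma^j\omega)$. For small $\delta$ and large $m$, the subtracted term is therefore less than $c_0\kappa/2$, whatever $\delta_0$ is. Hence
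\begin{equation}\label{mass2}
\nu_{t_0}(\varphi_n^{-1}\mathcal A')\ge c_0/6.
\end{equation}

\emph{Step 4: an auxiliary section.} Put $q=d^{N-1}$. Choose sections $b_1,\dots,b_q$ of the same degree such that the $b_a/b_1$ restrict to a basis of $\Qbar(E)$ over $f^*\Qbar(E)$. They are fixed at the outset, and we may assume that they are defined over $K$. By the tower law, the $q^m$ products $\prod_{j<m}f^{j*}b_{a_j}$ are linearly independent on $E$. In the Fubini-Study normalization, their values at $x$ form the tensor
\[
\mathbf B(x)=\bigotimes_{j<m}\mathbf b(f^jx),
\]
where $\mathbf b=(b_a)$ is evaluated at unit lifts.

Let $z\in\cC$ and $\rho_m(x,z)<3\kappa$. For suitable lifts, $\mathbf b(f^jx)=\mathbf b(f^jz)+\mathbf e_j$ with $\sum_j|\mathbf e_j|\le C\sqrt\kappa\,m$. Expand the tensor product. The terms with more than $\epsilon m$ factors $\mathbf e_j$ have total norm at most
\[
\kappa^{\epsilon m/2}\prod_j\bigl(C+\kappa^{-1/2}|\mathbf e_j|\bigr)\le C^m\kappa^{\epsilon m/2}.
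\]
The other terms lie in a space depending only on $z$, of dimension at most $\sum_{j\le\epsilon m}\binom mjq^j$. Choose $\epsilon$, depending only on $\eta$, so that this is at most $d^{\ell/2}$. Then on $\mathcal A'$ the tensor $\mathbf B$ stays within $C^m\kappa^{\epsilon m/2}$ of a space $V$ with $\dim V\le q^md^{-\ell/2}$.

The $2^{q^m}$ linear forms with coefficients in $\{0,1\}$ restrict to a ball of radius $q^m$ in $V^*$. This ball is covered by $(3q^m\kappa^{-\epsilon m})^{2\dim V}$ balls of radius $\kappa^{\epsilon m}$, which is fewer than $2^{q^m}$ for large $m$. Take the difference of two forms in the same small ball. It gives a section $s\notin I_E$, independent of $n$ and $\delta_0$, with
\[
h(s)\le Cm,\qquad\sup\|s\|\le C^m,\qquad\|s\|\le C^m\kappa^{\epsilon m/2}\ \text{ on }\mathcal A'.
\]
The bound on $h(s)$ holds because $f^*$ preserves the canonical supremum norms.

By (H1), we may take $\delta_0$ so small that $t_0\max_jv_{n,j}(s)\le1$. Then Lemma~\ref{Liouville} and \eqref{mass2} give
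\[
-Cm\le\int\log\|\varphi_n^*s\|\,d\nu_{t_0}\le Cm+\frac{c_0\epsilon}{12}\,m\log\kappa.
\]
This is false if $\kappa$ was chosen small enough in terms of $\epsilon$.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{main}}\label{sec:end}

Periodic points are dense in every periodic subvariety \cite{Fak03}, so (i) implies (ii). Clearly (ii) implies (iii). To prove that (iii) implies (i), we derive a contradiction from the situation of Section~\ref{sec:model}.

We use the following form of Poincar\'e recurrence. If $\omega\mapsto Z(\omega)$ is a measurable map from $\cU$ to the countable set of subvarieties of $X'$, and $Z(\sigma\omega)=f(Z(\omega))$, then $Z(\omega)$ is periodic for almost every $\omega$.

\emph{Step 1: the scale $d^n$.} The sections $s$ such that $\{n:\varphi_n^*s=0\}\in\omega$ span a prime ideal. The corresponding subvariety is periodic for almost every $\omega$, and it contains some $\varphi_n(Y)$. So it is $X'$. Hence, for each $i$ and almost every $\omega$,
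\[
\delta_{i,\omega}=\lim\nolimits_\omega d^{-n}v_{n,i}
\]
is a bounded valuation on $X'$. It is positive on $D$, and $f_*\delta_{i,\omega}=d\,\delta_{i,\sigma\omega}$. So these valuations form a thick family. The centre of $\delta_{i,\omega}$ contains $\varphi_n(y_i)$ for some $n$. By Propositions~\ref{thickcentre} and~\ref{model}(a), this centre is $E$ for almost every $\omega$.

Thus, along $\omega$, the numbers $v_{n,i}(s)$ are $o(d^n)$ for $s\notin I_E$, and of order $d^n$ for $0\ne s\in I_E$. In particular, for each $i$ they induce a valuation of $\Qbar(E)$ with values in the ultrapower of $\Z$.

\emph{Step 2: the next scale.} A valuation of a function field has finite rank. So the sequences $(v_{n,i}(s))_n$, for $s\notin I_E$ and all $i$, have only finitely many orders of magnitude along $\omega$. The largest one is not zero. Indeed, by Proposition~\ref{model}(b) there are finitely many varieties $\varphi_n(y_1)$, and their dimension is $p-1<\dim E$. So some section outside $I_E$ vanishes on all of them.

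Let $i(\omega)$ be the least index for which the largest order occurs. The sections for which it occurs, together with $I_E$, span the ideal of a subvariety $Z(\omega)\subsetneq E$. It contains $\varphi_n(y_{i(\omega)})$ for some $n$. The finite extension $\Qbar(E)/f^*\Qbar(E)$ does not change the orders of magnitude in a value group. Hence $i(\sigma\omega)=i(\omega)$ and $Z(\sigma\omega)=f(Z(\omega))$. So $Z(\omega)$ is periodic for almost every $\omega$.

Up to a null set, $\cU$ is now a countable union of invariant pieces, on each of which the index $i$ and the cycle of $Z(\omega)$ are constant. For such a piece, let $J\subset R$ be the ideal of the cycle, and put
\[
o_n=\min\{v_{n,i}(s):s\in J\text{ homogeneous}\}.
\]
Since $f^*J\subset J$, this sequence is nondecreasing. Since $J\supset I_E$, it is $O(d^n)$. Along each $\omega$ in the piece it has the largest order of magnitude. So (H1)--(H3) hold, and $v_\omega$ has centre $Z(\omega)$.

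\emph{Step 3: the rate of growth.} The function $e\ge1$ is now defined almost everywhere on $\cU$. We claim that $\int\log e\le\log d$. Take finitely many pieces, and let $O_n$ be the maximum of their sequences $o_n$. The numbers $\log(O_{n+1}/O_n)$ are nonnegative, and $O_n=O(d^n)$. By the definition of the measure on $\cU$ and truncation,
\[
\int_{\cU}\lim\nolimits_\omega\log(O_{n+1}/O_n)\le\log d.
\]
On each of the chosen pieces $\lim_\omega O_n/o_n$ is finite. So there the integrand differs from $\log e$ by the coboundary of a finite function, and the two have the same Birkhoff limits. Letting the pieces exhaust $\cU$ proves the claim.

By the ergodic theorem, some piece contains an invariant set $\Omega$ of positive measure on which $e_m(\omega)\le d^{m+o(m)}$.

\emph{Step 4: the contradiction.} Let $\omega\in\Omega$ be typical, and choose a nonzero section $s$ on $E$ with $v_\omega(s)>0$. The multiples of $s^{\lceil\lambda/v_\omega(s)\rceil}$ have value at least $\lambda$. So $c(v_\omega;k,\lambda)\le C\lambda k^{N-2}$ for $k,\lambda\ge1$. Comparing this with Proposition~\ref{entropy} gives $e_m(\omega)\ge d^{m-N\ell}/C$ for every $\eta$ and large $m$. Therefore $e_m(\omega)=d^{m+o(m)}$, and Proposition~\ref{entropy} shows that $(v_\omega)_{\omega\in\Omega}$ is a thick family on the normalization of $E$.

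By Proposition~\ref{thickcentre}, $Z(\omega)$ is the centre of a nontrivial element of $\Sigma$. But $Z(\omega)$ contains some $\varphi_n(y_i)$ and is different from $E$. This contradicts Proposition~\ref{model}(a), and Theorem~\ref{main} is proved. \qed

\end{document}
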